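# Zero-cycles and retract rationality of real quadric surface bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which real threefolds fibred over $\mathbb P^1$ in geometrically integral quadric surfaces are universally $CH_0$-trivial. All the threefolds $x^2+y^2+z^2=u\,p(u)$ of Colliot-Thélène and Pirutka are, and they are retract rational when $\deg p=2$. For general fibrations we find an obstruction, given by the parity of the degrees of real curves on a torsor under a Jacobian. It yields a smooth intersection of two quadrics in $\mathbb P^5_{\mathbb R}$ that has connected real locus and is not stably rational. We also show that, in characteristic zero, a smooth intersection of two quadrics in $\mathbb P^5$ is retract rational if and only if it is universally $CH_0$-trivial.

## 1. Introduction

All fields have characteristic zero. A smooth projective $k$-variety $X$ is (universally) *$CH_0$-trivial* if $\deg: CH_0(X_F)\to\mathbb Z$ is bijective for every field $F\supset k$. If $x\in X(k)$, this holds exactly when the generic point of $X$ is rationally equivalent to $x$ over $k(X)$ [ACTP, Lemma 1.3]. One has

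$$\text{rational}\Rightarrow\text{stably rational}\Rightarrow\text{retract rational}\Rightarrow CH_0\text{-trivial}.$$

Over $\mathbb R$, the last property forces $X(\mathbb R)$ to be nonempty and connected (see [CTP, §1.1]).

A *quadric fibration* will mean a quadric surface bundle $\pi:X\to\mathbb P^1_k$ with smooth total space, whose geometric fibres have rank at least 3 and are not all smooth. These are the standard models of the fibrations of "type (I)" in [CTP].

### Previous results

Let $p\in\mathbb R[u]$ be monic, separable and strictly positive, of degree $2g\ge2$. Let $X_p$ be the quadric fibration with affine equation
$$x^2+y^2+z^2=u\,p(u).$$
The main theorem of Colliot-Thélène and Pirutka [CTP, Thm. 1.1] says that $X_p$ is $CH_0$-trivial if and only if $u+v$ is a sum of four squares in the function field of $X_p\times\{w^2=v\,p(-v)\}$. They verify this condition for:

- $p=u^2+au+b$ with $b\ge a^2/3$;
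- even $p$ with nonnegative coefficients, and certain open sets of polynomials;
- quadratic $p$ satisfying a complex multiplication hypothesis.

They leave three questions open.

1. Are all the $X_p$ $CH_0$-trivial?
2. Are the $CH_0$-trivial ones rational, stably rational or retract rational, already for $p=u^2+1$?
3. Is there a real quadric fibration with nonempty connected real locus that is not $CH_0$-trivial?

Over the field of real Puiseux series, Benoist and Pirutka [BP] found threefolds $X_p$ that are not $CH_0$-trivial. Over the same field, Colliot-Thélène, Pirutka and Scavia [CTPS] found smooth intersections of two quadrics in $\mathbb P^5$ that are semi-algebraically connected and not $CH_0$-trivial. Both papers leave the case of $\mathbb R$ open.

Intermediate Jacobian torsors show that a smooth intersection of two quadrics in $\mathbb P^5$ is rational only if it contains a line [HT], [BW]. They also show that many quadric fibrations are irrational (Wittenberg, see [CTP, Thm. 13.2]). Those results do not concern stable rationality.

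I have not had access to the text of the preprint [CTSc] on real fibrations in almost Pfister quadrics. It may overlap with this paper, most plausibly with Theorems A(1) and B(1).

### Results

**Theorem A.** *Let $p$ be as above, of degree $2g$.*

1. *$X_p$ is $CH_0$-trivial. Thus the equivalent conditions of [CTP, Thm. 1.1] always hold.*
2. *$\operatorname{Sym}^gX_p$ is retract rational over $\mathbb R$. In particular, $X_p$ is retract rational whenever $\deg p=2$.*

For a quadric fibration, let $\rho:\Delta\to\mathbb P^1$ be the discriminant double cover, $g$ its genus, and $(J,\Theta)$ its Jacobian. The lines in the fibres of $\pi$ are parametrized by a smooth conic bundle $P\to\Delta$. Let $T$ be a component of the Picard scheme of $P$ consisting of line bundles of degree 1 on the fibres of $P\to\Delta$. It is a torsor under $J$. The *degree* of a curve in $T$ is its intersection number with $\Theta\in NS(J_{\mathbb C})=NS(T_{\mathbb C})$.

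A quadric fibration with a section is rational, so the next theorem covers all remaining cases of the $CH_0$-triviality problem.

**Theorem B.** *Let $\pi:X\to\mathbb P^1_{\mathbb R}$ be a quadric fibration without a section, with $X(\mathbb R)$ nonempty and connected. Let $2s\ge 2$ be the number of singular fibres over $\mathbb P^1(\mathbb R)$.*

1. *If $s=1$, then $X$ is $CH_0$-trivial.*
2. *If $s\ge2$, then $X$ is $CH_0$-trivial if and only if $T$ contains a curve of odd degree defined over $\mathbb R$.*
3. *If $s\ge2$, $g\ge2$ and $\operatorname{End}_{\mathbb R}(J)=\mathbb Z$, then $X$ is not $CH_0$-trivial.*
4. *If $g=1$, then $X$ is retract rational.*

A smooth intersection of two quadrics in $\mathbb P^5$ with a rational point is birational to a quadric fibration with $g=2$ (see §6). This gives a meaning to $T$ below.

**Theorem C.** *Let $Y\subset\mathbb P^5_k$ be a smooth complete intersection of two quadrics.*

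1. *$Y$ is retract rational if and only if it is $CH_0$-trivial.*
2. *For $k=\mathbb R$, this happens if and only if either $Y$ contains a real line, or $Y(\mathbb R)$ is nonempty and connected and $T$ contains a curve of odd degree defined over $\mathbb R$.*
3. *For a monic separable quintic $f$ with exactly three real roots, define $Y_f\subset\mathbb P^5_{\mathbb R}$ by*
$$\operatorname{Tr}(x^2)=0,\qquad \operatorname{Tr}(tx^2)=y^2,\qquad (x,y)\in\mathbb R[t]/(f)\oplus\mathbb R .$$
*Then $Y_f$ is smooth and irrational, and $Y_f(\mathbb R)$ is nonempty and connected. For $f=t^5-4t+2$ it is not $CH_0$-trivial, hence not stably rational. For $f=(t^2-4)(t^3-3t-3)$ it is retract rational.*

These theorems answer questions 1 and 3, the retract rationality part of question 2 for $\deg p=2$, and the question of [CTPS] for intersections of two quadrics. I do not prove that any $X_p$ is stably rational, nor that $X_p$ itself is retract rational when $\deg p\ge4$.

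Several ideas are borrowed. Extracting curves on an intermediate Jacobian from a decomposition of the diagonal is due to Voisin [Vo], and the use of torsors comes from [HT] and [BW]. Section 5 combines Saltman's lifting approach to retract rationality [Sa] with the description of bundles on a curve by modifications at a point, as in [DS].

## 2. Preliminaries

Let $\pi:X\to\mathbb P^1_k$ be a quadric fibration. Write $\mathcal O(1)=\rho^*\mathcal O(1)$ on $\Delta$. Then $\rho_*\mathcal O_\Delta=\mathcal O\oplus\mathcal O(-g-1)$ and $\omega_\Delta\simeq\mathcal O(g-1)$. Galois cohomology has coefficients $\mathbb Z/2$ unless stated otherwise. We use the following known facts.

**(F1)** ([CTSk, §2], [HVV, §3], [Ku, §3].) Let $\alpha\in\operatorname{Br}(\Delta)[2]$ be the class of $P$. The even Clifford algebra of $\pi$ is the direct image of a quaternion Azumaya algebra on $\Delta$ of class $\alpha$. Away from the branch points, $X$ is the Weil restriction of $P$ along $\rho$: a point corresponds to the two lines through it. A singular fibre of $\pi$ is the cone over the corresponding fibre of $P$.

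Call a field $K\supset k$ *splitting* if $\alpha$ vanishes in $\operatorname{Br}K(\Delta)$. This is equivalent to $\pi_K$ having a section, and it implies that $X_K$ is rational. If an odd degree extension of $K$ is splitting, so is $K$.

Call an integral variety $V$ *splitting* if $k(V)$ is. If $V$ is smooth and splitting, then $\alpha$ vanishes on $V\times\Delta$, so every residue field of $V$ is splitting.

**(F2)** $\operatorname{Pic}X=\operatorname{Pic}X_{\bar k}$ is free on the fibre class $\mathbf f$ and a relative hyperplane class. Over $\bar k$, choose a line $\lambda$ in a smooth fibre and a section $\gamma$ of $\pi$. Then $D\mapsto(D\cdot\lambda,D\cdot\gamma)$ is an isomorphism $\operatorname{Pic}X\simeq\mathbb Z^2$ sending $\mathbf f$ to $(0,1)$.

**(F3)** ([CTSk, Thms. 4.2, 4.3]; see [CTP, Thm. 2.4].) Let $z$ be a zero-cycle on $X_F$ with $\pi_*z=\operatorname{div}\varphi$, where $\varphi\in F(u)^\times$. Then $z=0$ in $CH_0(X_F)$ if and only if, for some $e\in F^\times$, the function $e\varphi$ is a reduced norm from the quaternion algebra $\alpha_{F(\Delta)}$. The latter condition is equivalent to $(e\varphi)\cup\alpha=0$ in $H^3(F(\Delta))$.

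**(F4)** (Merkurjev–Suslin and Kahn–Rost–Sujatha; see [CTP, Props. 2.2, 2.3].) For every field $K$, one has $H^3(K)=H^3(K,\mathbb Q_2/\mathbb Z_2(2))[2]$. For a smooth quadric surface $Q/K$, the map
$$H^3(K,\mathbb Q_2/\mathbb Z_2(2))\to H^3_{nr}(K(Q)/K,\mathbb Q_2/\mathbb Z_2(2))$$
is surjective.

**(F5)** (Witt [Wi].) A Brauer class on the function field of an integral curve over $\mathbb R$ is zero if it vanishes at almost all real points.

**Lemma 2.1.** *Let $k=\mathbb R$, and assume $X(\mathbb R)\ne\emptyset$ and $\alpha\neq0$. Let $\Omega\subset\Delta(\mathbb R)$ be the set where $\alpha$ is nonzero. Then $\rho$ has real branch points, and $X(\mathbb R)$ is connected if and only if $\Omega$ is a single circle.*

*Proof.* By (F5), $\Omega\ne\emptyset$. A smooth real quadric surface without real points is the product of two anisotropic conics. So (F1) gives $\Omega=\rho^{-1}(I)$, where $I\subset\mathbb P^1(\mathbb R)$ is the closure of the set of points with definite fibre.

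We have $I\neq\mathbb P^1(\mathbb R)$, and the discriminant changes sign at every real branch point. Hence $I$ is a disjoint union of arcs joining consecutive branch points, and the preimage of each arc is a circle.

The image of $X(\mathbb R)$ is the complement of the interior of $I$, and the nonempty real fibres are connected. Thus $X(\mathbb R)$, $I$ and $\Omega$ have the same number of components. ∎

In §§3–4, $X$ satisfies the hypotheses of Theorem B. Thus $\alpha\ne0$, the set $\Delta(\mathbb R)$ consists of $s$ circles, and $\Omega$ is one of them. A smooth splitting variety has no real point.

## 3. A criterion in $\operatorname{Pic}(X)/2$

Let $\Delta'$ be a second copy of $\Delta$, and put $k'=\mathbb R(\Delta')$.

**Proposition 3.1.** *Every class $\xi\in H^3(k'(X))$ that is unramified on $X_{k'}$ comes from $H^3(k')$.*

*Proof.* Put $K=k'(u)$ and $L=k'(\Delta)=\mathbb R(\Delta\times\Delta')$. The field $K(\sqrt{-1})$ has cohomological dimension 2, so $H^3(K,\mathbb Q_2/\mathbb Z_2(2))$ is killed by 2. By (F4), $\xi$ is the image of some $\xi_0\in H^3(K)$.

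Let $c$ be a closed point of $\mathbb P^1_{k'}$. The residue $\partial_c\xi_0$ lies in the kernel of $\operatorname{Br}k'(c)\to\operatorname{Br}k'(X_c)$. This kernel is zero if $c$ is inert in $\Delta_{k'}$. Otherwise it is generated by $\alpha(c')$, where $c'$ is a point above $c$, with the same residue field. Both statements follow from (F1) and [CTSk2, Prop. 7.2.4]. So there is a divisor $\Gamma=\sum n_{c'}c'$ on $\Delta_{k'}$ such that
$$\partial_c\xi_0=\sum_{c'\mapsto c}n_{c'}\operatorname{cores}_{c'/c}\alpha(c')\quad\text{for all }c. \tag{1}$$
Let $\bar\Gamma$ be its closure in $\Delta\times\Delta'$.

The reciprocity law on $\mathbb P^1_{k'}$ gives $\sum n_{c'}\operatorname{cores}_{c'/k'}\alpha(c')=0$ in $\operatorname{Br}k'$. Evaluate this at a general point $p'\in\Delta'(\mathbb R)$. It says that $\bar\Gamma$ has an even number of points on $\Omega\times\{p'\}$, counted with multiplicity. So the topological real line bundle defined by $\mathcal O(\bar\Gamma)$ is trivial along the circles $\Omega\times\{p'\}$.

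Let $O'$ be a component of $\Delta'(\mathbb R)$. If the bundle is nontrivial on the torus $\Omega\times O'$, add to $\bar\Gamma$ a curve $\Delta\times\{p'\}$ with $p'\in O'$. This makes it trivial on that torus and changes neither $\Gamma$ nor the bundle on the other tori. We may therefore assume that $\mathcal O(\bar\Gamma)$ has a nowhere vanishing continuous section on the compact set $\Omega\times\Delta'(\mathbb R)$.

Choose an affine open subset of $\Delta\times\Delta'$ containing all real points, and finitely many regular sections generating $\mathcal O(\bar\Gamma)$ there. Write the continuous section as a combination of these with continuous coefficients. By the Stone–Weierstrass theorem, we can approximate the coefficients by regular functions. This gives an algebraic section with no zero or pole on $\Omega\times\Delta'(\mathbb R)$. Equivalently, there is $\chi\in L^\times$ such that the support of $\operatorname{div}\chi-\bar\Gamma$ misses $\Omega\times\Delta'(\mathbb R)$.

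By (F5), $\alpha(c')=0$ for every closed point $c'$ of $\Delta_{k'}$ in that support. So (1) still holds with $\Gamma$ replaced by $\operatorname{div}\chi$. Hence
$$\xi_0-\operatorname{cores}_{L/K}\big((\chi)\cup\alpha\big)$$
has no residue on $\mathbb P^1_{k'}$, and therefore comes from $H^3(k')$. The corestriction term vanishes over $k'(X)$, because $\alpha$ vanishes over $L\otimes_Kk'(X)$ by (F1). ∎

Let $\Sigma\subset\operatorname{Pic}(X)/2$ be the subgroup generated by the splitting prime divisors of $X$.

**Proposition 3.2.** *$X$ is $CH_0$-trivial if and only if $\mathbf f\in\Sigma$.*

*Proof.* Let $F=\mathbb R(X)$, so that $F(\Delta')=k'(X)$. Let $u\in F$ and $u'\in k'$ be the pullbacks of the coordinate of $\mathbb P^1$, and let $\alpha'\in\operatorname{Br}k'$ be the copy of $\alpha$. For $e\in F^\times$ put
$$\xi_e=\big(e(u-u')\big)\cup\alpha'\in H^3(k'(X)).$$
Let $x\in X(\mathbb R)$ with $u(x)\neq\infty$. Apply (F3) to the generic point minus $x$. It shows that $X$ is $CH_0$-trivial if and only if
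$$\xi_e=(u(x)-u')\cup\alpha'\quad\text{for some }e\in F^\times. \tag{2}$$

The divisor of $e(u-u')$ on $X_{k'}$ is $\{u=u'\}+(\operatorname{div}e-X_\infty)_{k'}$. By (F1), $\alpha'$ vanishes in the function field of $\{u=u'\}$. For a prime divisor $D\subset X$, it vanishes in the function field of $D_{k'}$ exactly when $D$ is splitting.

Thus $\xi_e$ is unramified on $X_{k'}$ if and only if every component of odd multiplicity in $\operatorname{div}e-X_\infty$ is splitting. Such an $e$ exists if and only if $\mathbf f\in\Sigma$.

If (2) holds, then $\xi_e$ is unramified. Conversely, an unramified $\xi_e$ comes from $H^3(k')$ by Proposition 3.1. Specializing at a general $x\in X(\mathbb R)$ gives $\xi_e=(e(x)(u(x)-u'))\cup\alpha'$. So (2) holds for $e/e(x)$. ∎

**Proof of Theorems B(1) and A(1).** If $s=1$, then $\Omega=\Delta(\mathbb R)$, so $\alpha=(-1,-1)$ by (F5). A real singular fibre is a cone over the anisotropic conic, and so it is splitting. Hence $\mathbf f\in\Sigma$. The fibrations $X_p$ satisfy the hypotheses of Theorem B with $s=1$. ∎

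**Remark 3.3.** Theorem A(1) also has a direct proof from [CTP, Thm. 1.1]. The function $h=p/(1+u^2)^g$ is smooth and positive on the circle $\mathbb P^1(\mathbb R)$. Choose $r\in\mathbb R(u)$, regular on this circle and $C^1$-close to $h^{-1/2}$. Then $m=hr^2$ satisfies $m>0$ and $|u\,dm/du|<m$.

It follows that $\phi=upr^2=u(1+u^2)^gm$ is increasing on $\mathbb R$. So $(\phi(u)-\phi(-v))/(u+v)$ is nonnegative, hence a sum of four squares in $\mathbb R(u,v)$ by Pfister's theorem. On the other hand,
$$\phi(u)-\phi(-v)=r(u)^2(x^2+y^2+z^2)+r(-v)^2w^2 .$$
Nonzero sums of four squares form a group, so $u+v$ is one.

## 4. Computation of $\Sigma$ when $s\ge2$

In this section $s\geq2$, and $B$ denotes a smooth projective integral curve over $\mathbb R$.

**Lemma 4.1.** *$\Sigma$ is generated by the classes $\operatorname{pr}_{X*}Z$, where $B$ is splitting and geometrically connected and $Z\in CH_2(B\times X)$.*

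*Proof.* If $B$ is splitting, so is every integral surface $Z\subset B\times X$. If $Z$ has odd degree over a divisor of $X$, that divisor is splitting. Otherwise $\operatorname{pr}_{X*}Z$ is even. So these classes lie in $\Sigma$.

Conversely, let $D$ be a splitting prime divisor, $\tilde D\to D$ a resolution, and $x\in X(\mathbb R)$. Since $X_{\mathbb R(D)}$ is rational, the graph of $\tilde D\to X$ and $\tilde D\times\{x\}$ are rationally equivalent over the generic point of $\tilde D$. Their difference is therefore equivalent to a 2-cycle on $C\times X$, for some curve $C\subset\tilde D$.

The components of $C$ are splitting, and all its closed points have residue field $\mathbb C$. So the cycle lifts to the product of $X$ with the normalization of $C$. Its image in $\operatorname{Pic}X$ is $[D]$.

Finally, by (F2), cycles that are norms from $\mathbb C$ have even class in $\operatorname{Pic}X$. So we may discard the curves that are not geometrically connected. ∎

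### The torsor $T$

The Galois action on $NS(P_{\mathbb C})\simeq\mathbb Z^2$ fixes the canonical class and the fibre class, so it is trivial. Hence the components of $\operatorname{Pic}_{P/\mathbb R}$ are $J$-torsors. Those of fibre degree 1 are isomorphic to one another, by twisting with a real point of $\Delta$.

Moreover, $T$ depends only on $\alpha$. Indeed, let $P'\to\Delta$ be another smooth conic bundle of class $\alpha$. The closure of the graph of an isomorphism of generic fibres, twisted by $\omega_{P/\Delta}$, gives a line bundle of fibre bidegree $(-1,1)$ on $P\times_\Delta P'$. Tensoring with it identifies the torsors of $P$ and $P'$.

Since $s\ge2$, the surface $P$ has real points. So every morphism $B\to T$ comes from a line bundle $\mathcal N$ on $B\times P$ of degree 1 on the fibres over $B\times\Delta$. Such a line bundle exists exactly when $B$ is splitting.

Fix a geometrically connected splitting curve $B$. For any line bundle $\mathcal N$ on $B\times P$, define three quantities:

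- $d(\mathcal N)$ is its degree on $B\times\{\mathrm{pt}\}$;
- $\mu(\mathcal N)\in H^1(B(\mathbb C),\mathbb Z)\otimes H^1(\Delta(\mathbb C),\mathbb Z)$ is the mixed Künneth component of $c_1(\mathcal N)$;
- $\theta(\mathcal N)=-\mu(\mathcal N)^2/2$, computed on $B\times\Delta$.

By the formula for the class of the Poincaré bundle [ACGH, Ch. VIII, §2], $\theta(\mathcal N)$ is the degree of the pullback of $\Theta$ under the induced map $B\to\operatorname{Pic}_{P/\mathbb R}$.

Since $B(\mathbb R)=\emptyset$, every zero-cycle defined over $\mathbb R$ on $B$ or on $B\times P$ has even degree. This has two consequences.

**(a)** $d(\mathcal N)$ is even, because $P(\mathbb R)\ne\emptyset$.

**(b)** If $\mathcal N$ comes from $B\times\Delta$, then $\theta(\mathcal N)$ is even. Indeed, $\Delta(\mathbb R)\neq\emptyset$, so each component of $\operatorname{Pic}_{\Delta/\mathbb R}$ has a theta divisor defined over $\mathbb R$.

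**Proposition 4.2.** *If $T$ contains a curve of odd degree defined over $\mathbb R$, then $\Sigma=\{0,\mathbf f\}$. Otherwise $\Sigma=0$.*

*Proof.* Let $U\subset P\times X$ be the universal line. Let $X^\circ\subset X$ be the complement of the vertices of the singular fibres. Over $X^\circ$, the map $U\to X\times_{\mathbb P^1}\Delta$ is proper and bijective on geometric points, with smooth target. So it is an isomorphism there. We obtain morphisms
$$P\xleftarrow{\ \ell\ }X^\circ\times_{\mathbb P^1}\Delta\xrightarrow{\ \nu\ }X^\circ,$$
with $\nu$ finite and flat of degree 2. The curves $\lambda$ and $\gamma$ of (F2) lie in $X^\circ_{\mathbb C}$, and $\tilde\gamma=\ell(\nu^{-1}\gamma)$ is a section of $P_{\mathbb C}\to\Delta_{\mathbb C}$.

*Step 1: a cycle attached to $\mathcal N$.* Let $B$ be as above, and let $\mathcal N$ have fibre degree 1. Write $d=d(\mathcal N)$ and $\mu=\mu(\mathcal N)$. Consider the rank 2 bundle
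$$\mathcal S=(1\times\nu)_*(1\times\ell)^*\mathcal N\quad\text{on }B\times X^\circ .$$
Its class $c_2(\mathcal S)$ lies in $CH^2(B\times X^\circ)=CH^2(B\times X)$. We claim that $D=\operatorname{pr}_{X*}c_2(\mathcal S)$ satisfies
$$D\equiv\theta(\mathcal N)\,\mathbf f\pmod 2. \tag{3}$$

On $B_{\mathbb C}\times\lambda$, the bundle $\mathcal S$ is a sum of line bundles of bidegrees $(d,0)$ and $(d,1)$. So $D\cdot\lambda=d$, which is even by (a).

On $B_{\mathbb C}\times\gamma$, it is $(1\times\rho)_*\mathcal M$, where $\mathcal M=\mathcal N|_{B_{\mathbb C}\times\tilde\gamma}$. Write $c_1(\mathcal M)=a[B\times\mathrm{pt}]+d[\mathrm{pt}\times\Delta]+\mu$. For the direct image, Grothendieck–Riemann–Roch gives
$$c_1=(a-g-1)[B\times\mathrm{pt}]+2d[\mathrm{pt}\times\mathbb P^1],\qquad \operatorname{ch}_2=d(a-g-1)+\mu^2/2.$$
Hence $D\cdot\gamma=c_1^2/2-\operatorname{ch}_2=d(a-g-1)+\theta(\mathcal N)$. By (a) and (F2), this proves (3).

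An integral real curve of odd degree in $T$ has geometrically connected normalization. So (3) and Lemma 4.1 show that $\mathbf f\in\Sigma$ whenever $T$ contains a real curve of odd degree.

*Step 2: generators of $CH_2(B\times X)$.* Fix $B$ and $\mathcal N$, and consider $B\times X\to B\times\mathbb P^1$. Its generic fibre is an isotropic quadric, so its $CH_0$ is $\mathbb Z$. Geometrically, $\mathcal S$ restricts to $\mathcal O(1,0)\oplus\mathcal O(0,1)$ there. So $c_2(\mathcal S)$ restricts to a generator.

Let $c$ be a codimension 1 point of $B\times\mathbb P^1$. Since $\alpha$ vanishes on $B\times\Delta$, the conic over each point $c'\in B\times\Delta$ above $c$ has a rational point. The pushforwards of the corresponding lines generate $CH_1$ of the fibre over $c$, whether this fibre is smooth or a cone.

By the localization sequence, $CH_2(B\times X)$ is therefore generated by:

- $c_2(\mathcal S)$;
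- the cycles $U_*\Gamma$ swept out by lines, where $\Gamma$ is a 1-cycle on $B\times P$;
- cycles lying over closed points of $B\times\mathbb P^1$.

Cycles of the last kind are norms from $\mathbb C$, so they have even image in $\operatorname{Pic}X$.

*Step 3: surfaces swept out by lines.* Put $D'=\operatorname{pr}_{X*}U_*\Gamma$. Let $\Phi$ be the class on $B\times P$ of a fibre over $\Delta$. It is represented by a real divisor, so $\Gamma\cdot\Phi$ is even.

The divisor $U^*\lambda$ is supported on fibres of $P\to\Delta$. So $D'\cdot\lambda$ is a multiple of $\Gamma\cdot\Phi$ and is even.

Next, $D'\cdot\gamma=\Gamma\cdot[B\times\tilde\gamma]$. In cohomology we have
$$c_1(\mathcal N)=[B\times\tilde\gamma]+a'\Phi+d[\mathrm{pt}\times P]+\mu$$
for some integer $a'$. The numbers $\Gamma\cdot c_1(\mathcal N)$, $\Gamma\cdot\Phi$ and $d$ are even. Let $\mathcal M'$ be the line bundle on $B\times\Delta$ defined by the pushforward of $\Gamma$, and pull it back to $B\times P$. Modulo 2, using (b) in the last step,
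$$D'\cdot\gamma\equiv\mu(\mathcal M')\cdot\mu=\theta(\mathcal M')+\theta(\mathcal N)-\theta(\mathcal N\otimes\mathcal M')\equiv\theta(\mathcal N)-\theta(\mathcal N\otimes\mathcal M').$$
Both $\mathcal N$ and $\mathcal N\otimes\mathcal M'$ define morphisms $B\to T$.

Together with (3) and Lemma 4.1, this shows that $\Sigma\subset\{0,\mathbf f\}$, and that $\Sigma=0$ if all real curves in $T$ have even degree. ∎

Propositions 3.2 and 4.2 prove **Theorem B(2)**.

**Proof of Theorem B(3).** Suppose that $b:B\to T$ has odd degree $\deg b^*\Theta$. Then $B$ is geometrically connected and has no real point.

Let $b_*:\operatorname{Jac}B\to J$ be the induced homomorphism and $b^*$ its dual. Both are defined over $\mathbb R$, so $b_*b^*$ is multiplication by an integer $n$. Its trace on $H_1$ is $2\deg b^*\Theta$ [BL, §11.6]. Hence $ng$ is odd, and so is $n$.

The map $b^*$ multiplies the intersection form by $n$. It therefore induces an isometric embedding
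$$H^1(\Delta(\mathbb C),\mathbb F_2)\hookrightarrow H^1(B(\mathbb C),\mathbb F_2)$$
commuting with complex conjugation $\sigma$. We show that no such embedding exists.

*Case 1: $\rho$ has a nonreal branch point.* Join a real branch point to a branch point in the upper half-plane by an arc in that half-plane avoiding the other branch points. Its preimage is a loop $x$ on $\Delta(\mathbb C)$ that crosses $\sigma x$ exactly once. So $x\cdot\sigma x=1$.

On $B(\mathbb C)$ the involution $\sigma$ is free. A loop $y$ in general position meets $\sigma y$ in pairs of conjugate points, so $y\cdot\sigma y=0$. This is a contradiction.

*Case 2: all branch points are real.* The preimages of the intervals between consecutive branch points generate $H_1(\Delta(\mathbb C),\mathbb F_2)$. So $\sigma$ acts trivially, and $H^1(B(\mathbb C),\mathbb F_2)^\sigma$ contains a nondegenerate subspace of dimension $2g$.

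By the Hochschild–Serre sequence, the image of $H^1(B(\mathbb C)/\sigma,\mathbb F_2)$ has codimension at most 1 in these invariants. It is totally isotropic, since the covering has degree 2. Hence $2g-1\le g$, contradicting $g\ge2$. ∎

## 5. From $CH_0$-triviality to retract rationality

Now let $k$ be any field of characteristic zero, and let $\pi:X\to\mathbb P^1_k$ be a quadric fibration with a $k$-point $x$ on a smooth fibre. Choose the coordinate $u$ so that $\pi(x)=\infty$.

Let $\mathcal A$ be a quaternion Azumaya algebra on $\Delta$ of class $\alpha$. Over a dense open subset of $\mathbb P^1$, fix an identification of $X$ with the Weil restriction of the Severi–Brauer scheme of $\mathcal A$. This scheme parametrizes the right ideals of $\mathcal A$ that are subbundles of rank 2.

Let $n\ge1$ and $F=k(\operatorname{Sym}^nX)$. The generic point of $\operatorname{Sym}^nX$ is a closed point $z\in X_F$ of degree $n$. It maps isomorphically onto the zero locus in $\mathbb A^1_F$ of a monic polynomial $\varphi$ of degree $n$.

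Put $Z=\{\varphi=0\}\subset\Delta_F$. The point $z$ defines a right ideal of rank 2 in $\mathcal A|_Z$. Let $\mathcal I\subset\mathcal A_F$ be its preimage. It is locally free of rank one over $\mathcal A_F$, because right ideals in a maximal order over a discrete valuation ring are principal [Re, §18].

**Theorem 5.1.** *Suppose that $X$ is $CH_0$-trivial, that $n\in\{g-1,g\}$, and that*
$$h^0(\Delta_F,\mathcal I\otimes\omega_\Delta)=g-n .$$
*Then $\operatorname{Sym}^nX$ is retract rational.*

*Proof.* Embed a dense affine open subset of $\operatorname{Sym}^nX$ in an affine space. Let $A$ be the local ring of the affine space at the generic point of this subvariety. Its residue field is $F$.

It suffices to lift $z$ to an $A$-point of $\operatorname{Sym}^nX$, since such a lift is a rational retraction of the affine space onto the subvariety. We first lift the module $\mathcal I$ to $\Delta_A$, and then its inclusion into $\mathcal A_F$.

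*Step 1: $\mathcal I$ is stably free on the affine curve.* Put $\Delta^\circ=\Delta\smallsetminus\rho^{-1}(\infty)$, $\Lambda=\mathcal A(\Delta_F^\circ)$ and $I=\mathcal I(\Delta^\circ_F)$. The cycle $z-nx$ is rationally equivalent to zero. By (F3), there is $\delta$ in the generic fibre of $\mathcal A_F$ with $\operatorname{Nrd}\delta\in F^\times\varphi$.

Left multiplication by $\delta$ has determinant $(\operatorname{Nrd}\delta)^2$, and $\Lambda/I$ has $\mathcal O$-length 2 at each point of $Z$. So the finite length modules $I/(I\cap\delta\Lambda)$ and $\delta\Lambda/(I\cap\delta\Lambda)$ have the same length at every closed point.

There is only one simple $\Lambda$-module at each closed point, so these modules have the same composition factors. Since $\Lambda$ is hereditary, $[I]=[\delta\Lambda]=[\Lambda]$ in $K_0(\Lambda)$. Thus $I\oplus\Lambda^r\simeq\Lambda^{r+1}$ for some $r$.

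*Step 2: an extension without $H^1$.* Choose disjoint reduced effective divisors $Z_1,\dots,Z_r$ on $\Delta_F$ with $H^1(\mathcal A_F(Z_i))=0$. Choose $N$ with $H^1(\mathcal I(N)(-\sum Z_i))=0$. Choose $\mathcal A$-linear isomorphisms $\mathcal I(N)|_{Z_i}\simeq\mathcal A_F(Z_i)|_{Z_i}$.

Let $\mathcal G\subset\mathcal I(N)\oplus\bigoplus\mathcal A_F(Z_i)$ consist of the tuples $(a_0,\dots,a_r)$ with $a_0|_{Z_i}=a_i|_{Z_i}$ for all $i\ge1$. The two projections give exact sequences
$$0\to\mathcal A_F^r\to\mathcal G\to\mathcal I(N)\to0, \tag{4}$$
$$0\to\mathcal I(N)\big(-\textstyle\sum Z_i\big)\to\mathcal G\to\bigoplus\mathcal A_F(Z_i)\to0 .$$
The second shows that $H^1(\mathcal G)=0$. The first splits on $\Delta_F^\circ$, so $\mathcal G$ is free there by Step 1.

*Step 3: lifting $\mathcal G$.* After choosing a basis on $\Delta_F^\circ$, we have
$$\mathcal A_F(-m)^{r+1}\subset\mathcal G\subset\mathcal A_F(m)^{r+1}$$
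for some $m\geq1$, the twists being taken along $\rho^{-1}(\infty)$. So $\mathcal G$ is determined by a submodule of $\mathcal Q_F$, where $\mathcal Q=(\mathcal A(m)/\mathcal A(-m))^{r+1}$.

Let $k_\infty$ be the étale algebra of $\rho^{-1}(\infty)$, and put $R=k_\infty[t]/(t^{2m})$ with $t=1/u$. The point $x$ splits $\mathcal A$ over $k_\infty$, so $\mathcal A/\mathcal A(-2m)\simeq M_2(R)$. By Morita equivalence, submodules of $\mathcal Q_F$ correspond to submodules of $(R\otimes_k F)^{2r+2}$.

Since $k$ is algebraically closed in $F$, each field factor of $k_\infty$ remains a field after tensoring with $F$. The elementary divisor theorem therefore writes our submodule as $\tau(\mathcal Q_0\otimes F)$, with $\mathcal Q_0\subset\mathcal Q$ a submodule defined over $k$ and $\tau\in GL_{2r+2}(R\otimes F)$.

Lift $\tau$ to a matrix $\tilde\tau$ over $R\otimes A$. It is invertible, because $R\otimes A$ is finite over the local ring $A$. Define $\tilde{\mathcal G}\subset\mathcal A_A(m)^{r+1}$ as the preimage of $\tilde\tau(\mathcal Q_0\otimes A)$. There is an exact sequence
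$$0\to\tilde{\mathcal G}\to\mathcal A_A(m)^{r+1}\to(\mathcal Q/\mathcal Q_0)\otimes A\to0. \tag{5}$$
Thus $\tilde{\mathcal G}$ is $A$-flat with closed fibre $\mathcal G$, and so it is a vector bundle.

*Step 4: lifting $\mathcal I$.* Since $H^1(\mathcal G)=0$, the $r$ sections of $\mathcal G$ in (4) lift to $\tilde{\mathcal G}$. They define a subbundle $\mathcal A_A^r\subset\tilde{\mathcal G}$. Write the quotient as $\tilde{\mathcal I}(N)$. Then $\tilde{\mathcal I}$ lifts $\mathcal I$, and it is locally free of rank one over $\mathcal A_A$ by Nakayama's lemma.

The reduced norms of its transition functions define a line bundle $\operatorname{Nrd}\tilde{\mathcal I}$. The reduced norm is a nondegenerate quadratic form $\tilde{\mathcal I}\to\operatorname{Nrd}\tilde{\mathcal I}$, and
$$\det\tilde{\mathcal I}\simeq(\operatorname{Nrd}\tilde{\mathcal I})^{\otimes2}\otimes\det\mathcal A_A .$$
We claim that
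$$\operatorname{Nrd}\tilde{\mathcal I}\simeq\mathcal O(-n). \tag{6}$$

The line bundle $\mathcal L=(\operatorname{Nrd}\tilde{\mathcal I})(n)$ is trivial on the closed fibre, because $\operatorname{Nrd}\mathcal I=\mathcal O(-Z)$. By (5) and the definition of $\tilde{\mathcal I}$, its square is pulled back from $\Delta$. A line bundle on $\Delta$ that becomes trivial over $F$ is trivial, so $\mathcal L^{\otimes2}$ is trivial.

Hence $\mathcal L$ defines a morphism from the connected scheme $\operatorname{Spec}A$ to the finite étale scheme $J[2]$. This morphism is zero at the closed point, so it is zero. Since $A$ is local, (6) follows.

*Step 5: lifting the inclusion $j:\mathcal I\to\mathcal A_F$.* Let $\mathcal V=\mathcal Hom_{\mathcal A}(\tilde{\mathcal I},\mathcal A_A)$. The reduced trace identifies $\mathcal V$ with $\tilde{\mathcal I}^\vee$.

If $n=g$, then $H^1(\mathcal V_F)=H^0(\mathcal I\otimes\omega_\Delta)^\vee=0$, so $j$ lifts.

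If $n=g-1$, then (6) says that $\operatorname{Nrd}\tilde{\mathcal I}\simeq\omega_\Delta^{-1}$. So $\mathcal V\simeq\tilde{\mathcal I}\otimes\omega_\Delta$, and $\mathcal V$ carries a nondegenerate quadratic form with values in $\omega_\Delta$. By Mumford's theorem [Mu], the parity of $h^0$ is constant in a connected family of such bundles. We have $h^0(\mathcal V_F)=1$, so semicontinuity gives $h^0=1$ at every point of $\operatorname{Spec}A$. Since $A$ is reduced, Grauert's theorem shows that $j$ lifts.

*Step 6: recovering the point.* Let $\tilde j$ be a lift. By (6), $\operatorname{Nrd}\tilde j$ is a section of $\mathcal O(n)$ on $\Delta_A$. Since $n\le g$, it is a polynomial $\tilde\varphi\in A[u]$ of degree at most $n$. It reduces to a nonzero multiple of $\varphi$. So $A'=A[u]/(\tilde\varphi)$ is finite étale of degree $n$ over $A$ and lifts $F(z)$.

On $\tilde Z=\{\tilde\varphi=0\}\subset\Delta_A$, the image of $\tilde j$ is locally generated by an element of reduced norm zero. This element vanishes at no point of $\tilde Z$, since it vanishes at no point of $Z$. After splitting $\mathcal A$, it is therefore a $2\times2$ matrix whose image is a line subbundle. So it generates a right ideal of $\mathcal A|_{\tilde Z}$ that is a subbundle of rank 2.

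This ideal is an $A'$-point of $X$ lifting $z$. It gives the required $A$-point of $\operatorname{Sym}^nX$. ∎

**Proof of Theorem A(2).** Take $\mathcal A=\mathbb H\otimes\mathcal O_\Delta$, with $\mathbb H$ the Hamilton quaternions, and $n=g$. A section $a$ of $\mathcal I\otimes\omega_\Delta$ is a polynomial in $u$ of degree at most $g-1$ with coefficients in $\mathbb H_F$. Its image in $\mathbb H\otimes F(z)$ has reduced norm zero.

The field $F(z)$ embeds in $\mathbb R(X_p^g)$, so it is formally real and $\mathbb H\otimes F(z)$ is a division algebra. Thus $\varphi$ divides $a$, and $a=0$ for degree reasons. Apply Theorems A(1) and 5.1. ∎

**Proof of Theorem B(4).** If $g=1$, then $T$ is itself a curve of degree 1. So $X$ is $CH_0$-trivial by B(1) or B(2).

Take $n=1$. Here $\omega_\Delta$ is trivial. The reduced norm of a section of $\mathcal I$ is constant and vanishes on $Z$, so it is zero. The field $F=\mathbb R(X)$ is not splitting, because $X(\mathbb R)\ne\emptyset$. So $\mathcal A_F$ is generically a division algebra, and the section is zero. Apply Theorem 5.1. ∎

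## 6. Intersections of two quadrics

Let $Y\subset\mathbb P(V)=\mathbb P^5_k$ be the smooth base locus of a pencil of quadratic forms $q_u$. Let $M\subset V$ be the line corresponding to a $k$-point of $Y$.

The spaces $M^{\perp q_u}/M$ form a rank 4 bundle $\mathcal E$ on $\mathbb P^1$, with a quadratic form valued in $\mathcal O(1)$. Its fibre at $u$ is $q_u$ with one hyperbolic plane removed. It defines a quadric fibration $X\to\mathbb P^1$ with six singular geometric fibres, so $g=2$. Projection from $M$ shows that $X$ is birational to $Y$.

The variety $Y$ contains a $k$-line if and only if $\alpha=0$, and this holds if and only if $\alpha$ comes from $\operatorname{Br}k$. In that case $Y$ is rational. For these facts see [CTP, §14 and Prop. 14.1].

**Proof of Theorem C(1).** Suppose that $Y$ is $CH_0$-trivial. It has a zero-cycle of degree 1, hence a $k$-point by the theorems of Amer–Brumer and Springer [EKM, §§17–18]. It is then $k$-unirational [CTSSD, Prop. 2.3]. So $X$ has a $k$-point on a smooth fibre.

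We apply Theorem 5.1 with $n=1$ and with $\mathcal A$ the even Clifford algebra $C_0$. An isotropic vector $v$ corresponds to the right ideal $\{a\in C_0:va=0\}$. This identifies a smooth quadric surface with the Weil restriction of the Severi–Brauer scheme. Indeed, for the determinant form on $2\times2$ matrices it is the map $v\mapsto(\operatorname{im}v,\ker v)$.

It remains to prove that $h^0(\mathcal I(1))=1$. Let $W\subset V/M$ be the 3-dimensional subspace orthogonal to $M$ for all $q_u$. Then
$$\mathcal E=\ker\big((V/M)\otimes\mathcal O\to\mathcal O(1)\big)\simeq(W\otimes\mathcal O)\oplus\mathcal O(-1).$$
Antisymmetrization gives
$$\rho_*\mathcal A\simeq\mathcal O\oplus(\Lambda^2\mathcal E)(-1)\oplus(\Lambda^4\mathcal E)(-2),$$
so $H^0(\mathcal A(1))=H^0(\mathbb P^1,\mathcal O(1))\oplus\Lambda^2W$.

The generic point of $X$ is given by an isotropic vector $v\notin W_F$ in the fibre over some $u_0\in F$. The evaluation map from $H^0(\mathcal A_F(1))$ to the even Clifford algebra of that fibre has kernel $F\cdot(u-u_0)$. Its image is the subalgebra $C_0(W_F)$.

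Since $v\notin W_F$, the standard basis of the Clifford algebra shows that $va\ne0$ for every nonzero $a\in C_0(W_F)$. So $H^0(\mathcal I(1))=F\cdot(u-u_0)$. Thus $X$, and hence $Y$, is retract rational. The converse implication holds for all smooth projective varieties. ∎

**Proof of Theorem C(2).** We may assume that $Y(\mathbb R)$ is nonempty and connected and that $Y$ contains no real line. Then $X(\mathbb R)$ is connected, by birational invariance, and $\alpha$ does not come from $\operatorname{Br}\mathbb R$. So $s\ge2$, and Theorem B(2) applies. ∎

**Proof of Theorem C(3).** The pencil is $q_u=\operatorname{Tr}((u-t)x^2)+y^2$. It degenerates at six distinct points, namely the roots of $f$ and $\infty$. So $Y_f$ is smooth.

To find a real point, take $x\neq0$ supported on the complex factor of $\mathbb R[t]/(f)$, with $x^2$ purely imaginary and of the sign that makes $\operatorname{Tr}(tx^2)$ positive.

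Let $r_1<r_2<r_3$ be the real roots of $f$. The fibre of $X$ at $u\in\mathbb R$ is given by
$$\langle u-r_1,\ u-r_2,\ u-r_3,\ 1\rangle ,$$
which is definite exactly when $u>r_3$. Hence $\Delta$ is the curve $w^2=f(u)$, we have $s=2$, and $\Omega$ is the circle over $[r_3,\infty]$. By Lemma 2.1, $X(\mathbb R)$ is connected, and so is $Y_f(\mathbb R)$. Since $\alpha\ne0$, there is no real line on $Y_f$, so $Y_f$ is irrational by [HT].

The polynomial $t^5-4t+2$ is irreducible over $\mathbb Q$ by Eisenstein's criterion and has exactly three real roots. So its Galois group is $S_5$. Zarhin's theorem [Za] says that the Jacobian of $w^2=f(u)$ has geometric endomorphism ring $\mathbb Z$ when $f$ has degree $n\geq5$ and Galois group $S_n$. By Theorem B(3), $Y_f$ is not $CH_0$-trivial.

Finally, let $f=(t^2-4)(t^3-3t-3)$. Its real roots are $-2$, $2$ and some $r_3>2$. The identity $(u^3-3u)^2-4=(u^2-4)(u^2-1)^2$ gives a morphism of degree 3,
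$$\psi:\Delta\to E=\{y^2=(v^2-4)(v-3)\},\qquad (u,w)\mapsto\big(u^3-3u,\ (u^2-1)w\big).$$
It maps the circle over $[-2,2]$ to the circle over $[-2,2]$, and it maps $\Omega$ to the circle over $[3,\infty]$.

The curve $E$ is the discriminant curve of the quadric fibration $\langle1,1,v-3,v^2-4\rangle$. The associated class $\alpha_E$ is nonzero exactly on the circle over $[3,\infty]$. By (F5), $\alpha=\psi^*\alpha_E$.

Since $T$ depends only on $\alpha$, pullback of line bundles defines a real morphism $T_E\to T$ from the torsor attached to $\alpha_E$. Over $\mathbb C$ it is a translate of $\psi^*:\operatorname{Jac}E\to J$. So the pullback of $\Theta$ to the curve $T_E$ has degree $\deg\psi=3$. By C(2), $Y_f$ is retract rational. ∎

The quintics in Theorem C(3) form a connected family. So neither retract rationality nor $CH_0$-triviality is constant in connected families of smooth real intersections of two quadrics in $\mathbb P^5$.

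## References

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of Algebraic Curves I*, Springer, 1985.

[ACTP] A. Auel, J.-L. Colliot-Thélène, R. Parimala, Universal unramified cohomology of cubic fourfolds containing a plane, Progr. Math. 320 (2017), 29–55.

[BL] C. Birkenhake, H. Lange, *Complex Abelian Varieties*, 2nd ed., Springer, 2004.

[BP] O. Benoist, A. Pirutka, On the rationality of some real threefolds, J. Inst. Math. Jussieu 25 (2026), 1555–1577.

[BW] O. Benoist, O. Wittenberg, Intermediate Jacobians and rationality over arbitrary fields, Ann. Sci. Éc. Norm. Supér. 56 (2023), 1029–1084.

[CTP] J.-L. Colliot-Thélène, A. Pirutka, Certaines fibrations en surfaces quadriques réelles, arXiv:2406.00463 (numbering of the version accepted in 2026).

[CTPS] J.-L. Colliot-Thélène, A. Pirutka, F. Scavia, Variétés réelles semi-algébriquement connexes non stablement rationnelles, J. Éc. polytech. Math. 13 (2026), 1061–1098.

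[CTSc] J.-L. Colliot-Thélène, F. Scavia, Variétés réelles fibrées en quadriques presque de Pfister, preprint hal-05682664 (2026).

[CTSk] J.-L. Colliot-Thélène, A. N. Skorobogatov, Groupes de Chow des zéro-cycles des fibrés en quadriques, K-Theory 7 (1993), 477–500.

[CTSk2] J.-L. Colliot-Thélène, A. N. Skorobogatov, *The Brauer–Grothendieck Group*, Springer, 2021.

[CTSSD] J.-L. Colliot-Thélène, J.-J. Sansuc, P. Swinnerton-Dyer, Intersections of two quadrics and Châtelet surfaces I, J. reine angew. Math. 373 (1987), 37–107.

[DS] V. Drinfeld, C. Simpson, B-structures on G-bundles and local triviality, Math. Res. Lett. 2 (1995), 823–829.

[EKM] R. Elman, N. Karpenko, A. Merkurjev, *The Algebraic and Geometric Theory of Quadratic Forms*, AMS, 2008.

[HT] B. Hassett, Yu. Tschinkel, Rationality of complete intersections of two quadrics over nonclosed fields, Enseign. Math. 67 (2021), 1–44.

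[HVV] B. Hassett, A. Várilly-Alvarado, P. Varilly, Transcendental obstructions to weak approximation on general K3 surfaces, Adv. Math. 228 (2011), 1377–1404.

[Ku] A. Kuznetsov, Derived categories of quadric fibrations and intersections of quadrics, Adv. Math. 218 (2008), 1340–1369.

[Mu] D. Mumford, Theta characteristics of an algebraic curve, Ann. Sci. Éc. Norm. Supér. 4 (1971), 181–192.

[Re] I. Reiner, *Maximal Orders*, Academic Press, 1975.

[Sa] D. Saltman, Retract rational fields and cyclic Galois extensions, Israel J. Math. 47 (1984), 165–215.

[Vo] C. Voisin, On the universal $CH_0$ group of cubic hypersurfaces, J. Eur. Math. Soc. 19 (2017), 1619–1653.

[Wi] E. Witt, Zerlegung reeller algebraischer Funktionen in Quadrate. Schiefkörper über reellem Funktionenkörper, J. reine angew. Math. 171 (1934), 4–11.

[Za] Yu. G. Zarhin, Hyperelliptic jacobians without complex multiplication, Math. Res. Lett. 7 (2000), 123–132.
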